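\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\Rep}{\mathcal R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Len}{Len}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Energy function and dense orbits]{Energy function on Teichm\"uller space and dense mapping class group orbits}
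\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the energy of equivariant harmonic maps to the hyperbolic plane as a function on Teichm\"uller space. From its minimizing sequences and its minimum locus we deduce a dichotomy for the mapping class group action. A faithful representation of a closed surface group into $\mathrm{PSL}(2,\R)$ is either Fuchsian, or its orbit is dense among all non-elementary characters with the same Euler number. The only case excluded is Euler number zero in genus two, where the statement is false. We also characterize all dense orbits, and we prove that every invariant Radon measure carried by faithful characters is a multiple of Goldman's measure. As an application, for a faithful non-Fuchsian representation of non-zero Euler number, the minimum points of the energy are dense in the moduli space of Riemann surfaces.
\end{abstract}

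\maketitle
\tableofcontents

\section*{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$, with Teichm\"uller space $\T$ and mapping class group $\Mod$. Let $G=\mathrm{PSL}(2,\R)$ act on the hyperbolic plane $\HH$. A non-elementary representation $\rho:\pi_1(\Sigma)\to G$ has a unique equivariant harmonic map $u(z)$ for each $z\in\T$, and thus an energy function
\begin{align*}
E_\rho(z)=\frac12\int_{\Sigma}|du(z)|^2 .
\end{align*}
Toledo \cite{Toledo} showed that such functions are plurisubharmonic. Kim, Wan and Zhang \cite{KWZ} strengthened this to the plurisuperharmonicity of the reciprocal, and related the second variation at a holomorphic totally geodesic map to the Weil-Petersson metric. A main reason to study $E_\rho$ is that its global behavior reflects the action of $\Mod$ on representations. For instance, properness of the energy accounts for proper discontinuity on the Fuchsian locus \cite{GW}. In this paper we use $E_\rho$ to determine the orbit closure of every faithful $\rho$ outside that locus, with one exception in genus two.

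Let $\Rep_e$ be the manifold of conjugacy classes of non-elementary representations with Euler number $e$, and $\mu$ the volume of Goldman's symplectic form on it. One has $|e|\leq 2g-2$, with equality exactly for Fuchsian representations \cite{G88}. Goldman \cite[Conjecture 3.1]{G06} conjectured that $\Mod$ acts ergodically on the other components. March\'e and Wolff \cite{MW} proved this for $g=2$, $e=\pm1$, and found that $\Rep_0$ splits into two invariant open sets when $g=2$. They also tied the conjecture to Bowditch's question \cite{Bow}, whether a non-Fuchsian representation must send some simple closed curve to a non-hyperbolic element. Recently Lin \cite{Lin} proved ergodicity for $e=0$, $g\geq3$ (see also \cite{BFS}), and Wan \cite{Wan} proved it for $0<|e|\leq g-1$.

Ergodicity gives no information about a given representation. Individual orbits are understood for $\mathrm{SU}(2)$ \cite{PX}, and their study underlies the results on holonomies of translation and affine surfaces in \cite{Kap,Gha}. Deroin and Tholozan \cite{DT} point out the need for a description of orbit closures in $\Rep_e$. Our main theorem gives one for faithful representations. In Theorems \ref{A}--\ref{C} we assume
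\begin{align}\label{range}
|e|<2g-2,\qquad (g,e)\neq(2,0).
\end{align}

\begin{thm}\label{A}
The $\Mod$-orbit of every faithful representation in $\Rep_e$ is dense in $\Rep_e$.
\end{thm}

The proof goes through the following criterion, which holds for all representations.

\begin{thm}\label{B}
The orbit of $\rho\in\Rep_e$ is dense in $\Rep_e$ if and only if $\rho$ sends some simple closed curve to an elliptic element of infinite order.
\end{thm}

There is a corresponding rigidity statement for measures. It contains the ergodicity of $\mu$, and it also rules out singular invariant measures on the faithful locus.

\begin{thm}\label{C}
Let $\nu$ be a $\Mod$-invariant Radon measure on $\Rep_e$. Its restriction to the set of points with dense orbit is a constant multiple of $\mu$. In particular, if $\nu$-almost every representation is faithful, then $\nu$ is a multiple of $\mu$.
\end{thm}

As an application we locate the minima of the energy. We normalize $e$ so that $2\pi e$ is the signed area of an equivariant map.

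\begin{cor}\label{D}
Let $\rho$ be faithful with $0<e<2g-2$. Then $E_\rho$ attains its minimum $2\pi e$, and its minimum points have dense image in the moduli space $\T/\Mod$. Moreover, for every partition $(m_1,\dots,m_r)$ of $2g-2-e$, this is already true of the points $z$ at which $u(z)$ is holomorphic with branch points of orders $m_1,\dots,m_r$.
\end{cor}

Even the existence of one such point for each partition is more than Goldman conjectured for these representations \cite[Conjecture 3.9]{G06}. Existence of a minimum was proved by Deroin and Tholozan \cite{DT} when $e=2g-3$, and by Lin \cite{Lin} when all simple closed curves are hyperbolic and for almost every $\rho$.

We now explain the method. Theorem \ref{A} follows from Theorem \ref{B} and the next result.

\begin{thm}\label{E}
Let $\rho:\pi_1(\Sigma)\to G$ satisfy the following condition.
\begin{itemize}
\item[$(*)$] No simple closed curve is sent to an elliptic element, and no essential pair of pants is sent to a group with a fixed point on $\partial\HH$.
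\end{itemize}
Then $\rho$ is Fuchsian.
\end{thm}

The second half of $(*)$ is automatic for faithful $\rho$. It is essential that we produce an elliptic curve and not merely a non-hyperbolic one, because parabolic curves give no recurrence. Following \cite{DT}, we take a minimizing sequence for $E_\rho$ and pass to a nodal limit, on whose components the harmonic maps become conformal. The main work is to show that under $(*)$ every node is a pair of opposite cusps. For this we drag punctures across the limit and use Dehn twists, together with equidistribution theorems of Hedlund and Weyl, to manufacture elliptic curves. It follows that $E_\rho$ has a minimum and that each component of its minimum locus is bounded in moduli space. On the other hand, a cut-and-paste argument with harmonic $1$-forms shows that no component is bounded if there is a branch point. The surgery is the one used by Osserman \cite{Oss} for minimal surfaces and by Gabai \cite{Gab} for maps between surfaces. Theorems \ref{B} and \ref{C} use twist flows, in the manner of \cite{PX,GX,MW}.

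\begin{rem}
Some hypothesis on $\rho$ is needed in Theorem \ref{A}, since discreteness of the image is preserved by $\Mod$ and prevents the existence of elliptic elements of infinite order. We do not decide whether every non-faithful representation with dense image has a dense orbit. By Theorems \ref{B} and \ref{E}, an exception would have to send a simple closed curve to an element of finite order, or be reducible on a pair of pants.
\end{rem}

The paper is organized as follows. Section \ref{sec1} collects standard facts. Section \ref{sec2} studies the orbit of a representation with an elliptic curve. Section \ref{sec3} describes limits of minimizing sequences under $(*)$. Section \ref{sec4} treats the minimum locus and proves Theorem \ref{E}. The other results are deduced in Section \ref{sec5}.

\section{Preliminaries}\label{sec1}

A \emph{curve} is an essential simple closed curve, and a \emph{handle} is an embedded one-holed torus. When a representation is understood, we use the same letter for a loop, its image in $G$, and a lift of the image to $\mathrm{SL}(2,\R)$. The identity is not counted as elliptic.

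\subsection{Energy and area}

Let $Z$ be a compact oriented surface and $\sigma:\pi_1(Z)\to G$. A \emph{$\sigma$-map} is a piecewise smooth equivariant map $f:\widetilde Z\to\HH$. Let $\Area(f)$ be its unsigned area over $Z$, and $\Len(f)$ the length of the image of $\partial Z$. We use the Ehresmann-Thurston principle in the following form. If $\sigma_n\to\sigma$, then $f$ is a limit, with all derivatives on each smooth piece, of $\sigma_n$-maps. These can be chosen equal to $f$ on given lifts of finitely many disjoint discs. In particular, a branched local diffeomorphism deforms to one with the same branch orders.

For $\rho:\pi_1(\Sigma)\to G$, let $m(\rho)$ be the infimum of the areas of $\rho$-maps. If $\rho$ is non-elementary, $u(z)$ exists and is unique \cite{Don,Cor}. The function $E_\rho$ is smooth, and its differential is a constant multiple of the real part of the Hopf differential of $u(z)$ \cite{Wen}. We have
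\begin{align*}
2\pi|e|\leq m(\rho)=\inf_{\T}E_\rho .
\end{align*}
Indeed, energy dominates area, and a smooth map $f$ has energy at most $\Area(f)+o(1)$ for the conformal class of $f^*g_\HH+\varepsilon g_0$ as $\varepsilon\to0$, where $g_0$ is a fixed metric. For $e>0$, one has $E_\rho(z)=2\pi e$ exactly when $u(z)$ is holomorphic. Then $u(z)$ is the developing map of a branched hyperbolic structure, with $2g-2-e$ branch points counted with their orders. Conversely, an equivariant orientation-preserving branched local homeomorphism is holomorphic for the complex structure that it pulls back.

\begin{lemma}\label{glue}
Cut $\Sigma$ along disjoint curves into pieces $Z$, and let $\varphi_n\in\Mod$. Suppose that on each piece some conjugates of $\rho\circ\varphi_n$ converge to $\sigma_Z$, and let $f_Z$ be a $\sigma_Z$-map. Then
$m(\rho)\leq\sum_Z(\Area(f_Z)+\Len(f_Z))$.
\end{lemma}
\begin{proof}
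Deform the $f_Z$ to maps equivariant under $\rho\circ\varphi_n$. Across each curve, join the two boundary paths by the geodesic homotopy. The integral of the norm of a normal Jacobi field along a geodesic segment of $\HH$ is at most the sum of its norms at the endpoints. So the homotopy has area at most the sum of the lengths of the two paths. Now let $n\to\infty$.
\end{proof}

\subsection{Isometries and traces}\label{iso}

Let $d\in G$ be hyperbolic or parabolic, with translation length $\ell=\ell(d)$. Write $d=e^X$, and let $|X|_p$ be the norm of the Killing field $X$ at $p\in\HH$. Put $h_X=\ell\sinh r$ in the hyperbolic case, where $r$ is the signed distance to the axis, positive on the right. Put $h_X=\tau/\operatorname{Im}z$ if $d(z)=z+\tau$. Then $h_X$ is linear in $X$, and
\begin{align}\label{level}
|X|^2=\ell^2+h_X^2,\qquad |\nabla h_X|=|X|,\qquad h_X''=h_X\ \text{ along geodesics}.
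\end{align}
In particular $\log|X|$ is $1$-Lipschitz. As long as $|X|_p$ is bounded, it is comparable to the displacement of $p$ by $d$.

The level sets of $h_X$ are the orbits of $e^{tX}$. We call them the \emph{levels} of $d$. Two points lie on the \emph{same side} of $d$ if the values of $h_X$ have non-negative product, which always holds for parabolic $d$. We will repeatedly use this observation.
\begin{itemize}
\item[(T)] If $p,q$ lie on the same side of $d$, and $|X|_p$, $|X|_q$ are bounded and comparable, then some $d^jq$ is at bounded distance from $p$.
\end{itemize}

Let $x,y\in\mathrm{SL}(2,\R)$ be non-elliptic with lower left entries $c,c'\neq0$. Write their fixed points as $a\pm r$ and $a'\pm r'$. Then
\begin{align}\label{product}
\tr(xy)=\tfrac12\tr x\tr y+cc'\left(r^2+r'^2-(a-a')^2\right).
\end{align}

Let $a,b$ be standard generators of a handle and $\kappa=\tr[a,b]$. The representation is reducible over $\mathbb C$ exactly when $\kappa=2$. If $\kappa<2$, then $a$ and $b$ are hyperbolic with crossing axes. If $2<\kappa\leq18$, then some non-separating curve of the handle is not hyperbolic. These facts are from \cite{G03}; see also \cite[Section 2]{MW}.

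A \emph{loop at} a curve $d$ is a simple loop based on $d$ and otherwise disjoint from it. Let $x,y$ be disjoint loops at $d$ leaving on opposite sides. We orient them so that $x'=x^{-1}d$ and $y'=y^{-1}d^{-1}$ are the third boundaries of the pairs of pants that they span with $d$. Then the product of $x$ or $x'$ with $d^jyd^{-j}$ or $d^jy'd^{-j}$ is a simple closed curve for every $j\in\Z$.

\section{Elliptic curves and twist flows}\label{sec2}

In this section we assume \eqref{range}. For a curve $c$, let $U_c\subset\Rep_e$ be the open set where $c$ is elliptic, and $U_c^\infty$ the subset where it has infinite order. Regluing along $c$ by the rotations that commute with $\rho(c)$ defines an analytic circle action $\theta^c_t$ on $U_c$, which preserves $\mu$. The Dehn twist along $c$ acts as $\theta^c_t$, with $t$ the rotation angle of $\rho(c)$. Let $V_c$ be the Hamiltonian vector field of $\tr c$, defined up to sign on all of $\Rep_e$. On $U_c$ it is a nowhere vanishing multiple of the generator of $\theta^c$ \cite{G86}.

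We compute in $\mathrm{SU}(1,1)$, with $\rho(c)$ diagonal, and write $(\alpha,\beta)$ for the first row of a matrix. If $c=a$ is non-separating and $b$ meets $a$ once, then
\begin{align}\label{dual}
\tr b\,(\theta^a_t\rho)=2\re(\alpha e^{\sqrt{-1}t/2}),\qquad|\alpha|\geq1 .
\end{align}
So $b$ is elliptic, with non-constant trace, on an arc of every $\theta^a$-orbit.

\begin{lemma}\label{span}
Let $a$ be non-separating. At each point of $U_a$, the vector $V_a$ and the vectors $V_b$, for $b$ meeting $a$ once, span the tangent space.
\end{lemma}
\begin{proof}
We argue with the differentials of the traces. Let $x$ be non-separating and disjoint from $a$, and choose $b$ meeting each of $a,x$ once. By \eqref{dual} we may assume $\tr b\neq0$, after twisting $b$ along $a$. The curves $bx^{\pm1}$ meet $a$ once, and $\tr b\tr x=\tr(bx)+\tr(bx^{-1})$. So the differential of $\tr x$ lies in the span.

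Take standard generators of $\pi_1(\Sigma)$ such that $a$ crosses one of them once and misses the others. On irreducible representations, the traces of products of at most three distinct generators define an immersion of the character variety. By the trace identities, it suffices to take, for each set of at most three generators, one product of them in any order and with any exponents $\pm1$. One such product is simple, since a ribbon graph with one vertex has a non-crossing Euler circuit. It is non-separating and meets $a$ at most once. Hence the span is everything.
\end{proof}

\begin{lemma}\label{sep}
Let $c$ be separating and $\rho\in U^\infty_c$. There is a non-separating curve $a$ such that either $\rho\in U_a^\infty$, or $t\mapsto\tr a\,(\theta^c_t\rho)$ has a simple zero.
\end{lemma}
\begin{proof}
Let $x,y$ be loops at $c$ on opposite sides, with $x$ non-separating and with rows $(\alpha,\beta)$, $(\alpha',\beta')$. Along the flow, the non-separating curve $xy$ has trace $2\re(\alpha\alpha')+2|\beta\beta'|\cos(t+t_0)$. So it suffices to achieve
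\begin{align}\label{goal}
|\re(\alpha\alpha')|<|\beta\beta'| .
\end{align}
Let $(\omega,0)$ be the row of $c$, so $\omega\notin\R$. Then $x'=x^{-1}c$ has first entry $\bar\alpha\omega$.

Suppose $g=2$, and let $x,y$ be generators of the two handles, with $c$ the commutator on the side of $x$. They are hyperbolic, so $\beta\beta'\neq0$. As $x'$ is conjugate to $x^{-1}$, we have $\re\alpha=\re(\bar\alpha\omega)$, that is $\alpha/\bar\alpha=\omega$. Since $e$ is odd, the commutator on the other side is $-c^{-1}$, so $\alpha'/\bar\alpha'=-\bar\omega$. Thus $\re(\alpha\alpha')=0$.

Suppose $g\geq3$, and consider a side of genus at least two. It contains a handle $T$ with non-trivial boundary holonomy. If all generators of the other handles of this side are trivial, a band sum of one of them with $\partial T$ is non-separating and has holonomy conjugate to $\rho(c)$, and we are done. Otherwise we find disjoint curves $v,w$ on this side, joined by an arc, with $v$ not elliptic, $w$ non-separating, and $v,w$ not commuting.
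\begin{itemize}
\item If $\partial T$ is not elliptic, take $v=\partial T$ and let $w$ be a generator of $T$ that does not commute with it.
\item If $\partial T$ is elliptic, the generators of $T$ are hyperbolic with crossing axes. Take for $w$ a non-trivial generator of another handle, and for $v$ a generator of $T$ that does not commute with $w$.
\end{itemize}
Extend the arc across $v$ to $c$. Twisting along $v$ gives non-separating loops $x_j$ at $c$ with constant trace and $|\alpha_j|\to\infty$. On the other side there are loops $y_j$ with $|\alpha_j'|\to\infty$, by the same argument if its genus is at least two, and by twisting one generator along the other if it is a handle.

Along a subsequence, $\alpha_j/|\alpha_j|\to\pm\sqrt{-1}$ and $\alpha'_j/|\alpha'_j|\to\omega'$. The numbers $\sqrt{-1}\omega'$ and $\sqrt{-1}\omega\omega'$ are not both real, while $|\beta_j\beta_j'|/|\alpha_j\alpha_j'|\to1$. So \eqref{goal} holds for $(x_j,y_j)$ or for $(x_j',y_j)$ when $j$ is large.
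\end{proof}

\begin{prop}\label{interior}
If $\rho\in U^\infty_c$ for some curve $c$, then the closure $\mathcal C$ of its orbit contains a non-empty open subset of some $U_a$.
\end{prop}
\begin{proof}
For every curve $b$, the set $\mathcal C\cap U_b^\infty$ is invariant under $\theta^b$. By Lemma \ref{sep} and \eqref{dual}, $\mathcal C$ contains an analytic arc on which some non-separating curve is elliptic with non-constant trace.

Consider all pairs $(a,\psi)$, where $a$ is non-separating, $\psi$ is an analytic map from an open cube to $\mathcal C\cap U_a$, and $\tr a\circ\psi$ is not constant. Choose one for which the maximal rank $k$ of $d\psi$ is largest. The parameters at which $a$ has infinite order are dense and $\mathcal C$ is closed. So we may replace $\psi$ by $(s,t)\mapsto\theta^a_t\psi(s)$, and then $V_a$ lies in the image of $d\psi$.

Let $b$ meet $a$ once. By \eqref{dual}, $b$ is elliptic with non-constant trace on a smaller cube. Saturating this cube by $\theta^b$ gives another admissible pair. Hence $V_b$ and the image of $d\psi$ span a space of dimension at most $k$ on the smaller cube, and so everywhere by analyticity. At a point where $d\psi$ has rank $k$, its image therefore contains every $V_b$. By Lemma \ref{span}, $k=\dim\Rep_e$.
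\end{proof}

\begin{prop}\label{ac}
Let $\nu$ be an invariant Radon measure on $\Rep_e$. For every curve $c$, the restriction $\nu_c$ of $\nu$ to $U_c^\infty$ is absolutely continuous with respect to $\mu$.
\end{prop}
\begin{proof}
An irrational rotation is uniquely ergodic. Disintegrating along the circles, we see that $\nu_c$ is $\theta^c$-invariant.

Let $a,b$ meet once. By \eqref{dual}, $b$ has finite order at only countably many points of each $\theta^a$-orbit, and the same holds with $a,b$ exchanged. Hence $\nu_a=\nu_b$ on $U_a\cap U_b$. Write $\nu_a=\phi\mu$, with $\phi$ a distribution on $U_a$. Then $V_a\phi=0$ on $U_a$, and $V_b\phi=0$ on $U_a\cap U_b$.

Fix a point of $U_a$. For $t$ in some interval, $\theta^a_t$ moves it into $U_b$. For these $t$, the Hamiltonian field of $\tr b\circ\theta^a_t$ annihilates $\phi$ near the point. By \eqref{dual}, $\tr b$ is a linear combination of two of these functions, so $V_b\phi=0$ on all of $U_a$. By Lemma \ref{span}, $\phi$ is locally constant.

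Now let $c$ be separating. Near a simple zero as in Lemma \ref{sep}, the curve $a$ is elliptic, and by $\theta^c$-invariance it has infinite order $\nu_c$-almost everywhere. There $\nu_c\leq\nu_a$, so $\nu_c$ is absolutely continuous in a neighborhood of the whole $\theta^c$-orbit. The points of $U_c^\infty$ outside these neighborhoods lie in the countably many sets $U_a^\infty$ with $a$ non-separating.
\end{proof}

\section{Limits of minimizing sequences}\label{sec3}

Throughout this section $\rho$ satisfies $(*)$. Then $\rho$ is non-elementary, and every curve is hyperbolic or parabolic. We consider sequences $\rho_n=\rho\circ\varphi_n$ with $\varphi_n\in\Mod$, and we pass to subsequences without comment. A \emph{frame} for a subsurface $Z$ is an element $g_n\in G$. To read $\rho_n|_Z$ in the frame is to consider $g_n^{-1}\rho_ng_n$, and the \emph{base point} of the frame is $g_n(\sqrt{-1})$. Ellipticity is an open condition, so no curve is elliptic in a limit of such restrictions.

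\subsection{Configurations}

\begin{defn}
A \emph{block} is a compact connected surface $Z$ with $\chi(Z)<0$, together with a representation $\sigma$ of $\pi_1(Z)$ for which no curve is elliptic, of one of the following kinds. It is \emph{trivial} if $\sigma$ is trivial. It is \emph{positive} (resp.\ \emph{negative}) if the interior of $Z$ is given the structure of a punctured compact Riemann surface, with a non-constant holomorphic (resp.\ anti-holomorphic) equivariant map $u$ to $\HH$. The area of the block is that of $u$, and is zero in the trivial case.
\end{defn}

By the Schwarz-Pick lemma, the holonomy around a puncture is not hyperbolic. If it is trivial, we call the end \emph{removable}; in this case $u$ extends over the puncture. If it is $z\mapsto z\pm1$ and the block is positive, then $e^{2\pi\sqrt{-1}u}$ is a bounded holomorphic function without zeros near the puncture, with winding number $\pm1$. So it is a local coordinate, and the end is a hyperbolic \emph{cusp}. The negative case is symmetric.

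\begin{defn}
A \emph{configuration} consists of a sequence $\rho_n$, a system of disjoint curves called \emph{nodes}, and frames for the complementary pieces in which $\rho_n$ converges to blocks. It is \emph{minimal} if the total area of the blocks is $m(\rho)$.
\end{defn}

Truncating the ends and applying Lemma \ref{glue} shows that the total area is always at least $m(\rho)$. At a node $d=e^X$ we compare the base points of the two blocks adjacent to a lift of $d$. A Dehn twist along $d$ moves one of them by $d$, so (T) applies. At a base point $o$, the number $|X|_o$ tends to zero for a removable end, and to a positive limit for a cusp. In both cases $\ell(d)\to0$.

The next lemma is essentially in \cite{DT}.

\begin{lemma}\label{limit}
Let $z_n\in\T$ be such that $E_\rho(z_n)\to m(\rho)$ and the Hopf differentials of $u(z_n)$ tend to zero in $L^1$. Such sequences exist. After a change of markings, the maps $u(z_n)$ converge to the blocks of a minimal configuration, whose nodes are the curves with hyperbolic length tending to zero on $z_n$.
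\end{lemma}
\begin{proof}
The Teichm\"uller metric is complete and its dual norm is the $L^1$ norm, so Ekeland's variational principle gives such a sequence. By Deligne-Mumford compactness we may assume that the hyperbolic metrics converge, away from the nodes, to complete metrics of finite area. The Bochner formula and the energy bound control the derivatives of $u(z_n)$ on compact subsets. On each piece choose the frame whose base point is the image of a fixed point. Then the maps and the representations converge. The limit map is harmonic with zero Hopf differential, so it is holomorphic, anti-holomorphic or constant. In the last case the limit representation fixes a point of $\HH$. It is then trivial, because the group of the piece is generated by simple loops and these are not elliptic. The total area is the total energy of the limits, which is at most $m(\rho)$.
\end{proof}

\begin{lemma}\label{holonomy}
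The image $\Lambda$ of a non-trivial block is dense in $G$ or is a lattice. If it is a lattice, then each of its parabolic points is, up to $\Lambda$, the fixed point of a cusp of the block.
\end{lemma}
\begin{proof}
An elementary group preserves a bounded primitive of the area form. By Stokes' theorem on truncations, the block would then have area zero. So $\Lambda$ is dense, or discrete and non-elementary. In the discrete case fill in the removable ends. The induced map to $\HH/\Lambda$ is proper and open, hence onto, and both assertions follow.
\end{proof}

\begin{lemma}\label{cusps}
In a minimal configuration, let both ends of a node $d$ be cusps. Then the two blocks have the same sign, $d$ is hyperbolic, and the base points lie on opposite sides of $d$.
\end{lemma}
\begin{proof}
The sign of $h_X$ at the base point is determined by the sign of the block and the orientation that it induces on $d$. The two ends induce opposite orientations. So the base points are on the same side exactly when the blocks have opposite signs. In that case, by (T), we can twist along $d$ so that $\rho_n$ converges on the union of the two blocks. In the limit the two cusps have the same ideal point. Truncate them along the same horocycle and join them by an annulus mapped into that horocycle. This lowers the total area, contradicting Lemma \ref{glue}.
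\end{proof}

\subsection{Trivial blocks}

\begin{lemma}\label{local}
The following are impossible for a sequence $\rho_n$:
\begin{itemize}
\item[(i)] the commutator of the generators of a handle has trace tending to $2$;
\item[(ii)] $\rho_n$ converges in some frame on a four-holed sphere, and the limit is trivial on one of two pairs of pants into which it is divided.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $\kappa$ be the trace. By $(*)$, $\kappa>2$ for large $n$, and by Section \ref{iso} some generator $a$ is parabolic. Normalize $\tr a=2$ and let $b$ be a dual generator. The traces of the curves $a^jb$ form an arithmetic progression with difference $\pm\sqrt{\kappa-2}$. One of them is elliptic.

(ii) Let $d=e^X$ be the dividing curve and $x,y$ boundary loops at $d$, with $X\to0$ and $y\to1$. Put $y_t=e^{tX}ye^{-tX}$ and
\begin{align*}
f(t)=\tr(xy_t),\qquad f_1(t)=\tr(x^{-1}d\,y_t).
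\end{align*}
At integers these are traces of curves. Put $d$ in diagonal or triangular form. Since both pairs of pants are irreducible, $f$ is a non-constant combination of $1,e^{\pm\ell t}$, or a quadratic polynomial. In particular it is unbounded. The same computation shows that $f(t+\frac12)+f_1(t)$ is constant. The values $f(0)$ and $f_1(0)$ both tend to the limit of $\tr x$, which has absolute value at least $2$. Hence one of the two functions has a real zero.

Call this function $F$. It satisfies $F'''=\ell^2F'$, so
\begin{align}\label{slow}
F''=\ell^2F+k,\qquad F'^2=\ell^2F^2+2kF+k'
\end{align}
for constants $k,k'$. Evaluating at $t=0$ shows that $k,k'\to0$. Thus $F'\to0$ uniformly on $\{|F|\leq2\}$, and the integer nearest to the zero gives an elliptic curve.
\end{proof}

\begin{cor}\label{self}
In a configuration, a node with a removable end joins two distinct blocks, and every trivial block is a pair of pants.
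\end{cor}
\begin{proof}
Suppose that both ends of $d$ are on one block and $d\to1$ at one of them. In a handle with generators $d,b$ built from that block, $bd^{-1}b^{-1}$ is bounded with trace tending to $2$. This contradicts (i). A block other than a pair of pants contains a handle or a four-holed sphere, so it is not trivial, by (i) and (ii).
\end{proof}

\begin{lemma}\label{absorb}
If a minimal configuration has a trivial block, then there is a minimal configuration with a removable end and no trivial block.
\end{lemma}
\begin{proof}
Let $W$ be a trivial block, with boundary loops $d=xx'$, where $d$ has the greatest translation length $\ell$. All three traces tend to $2$. They are not all equal to $2$, since $W$ is irreducible, so $\ell>0$. Write
\begin{align*}
d=\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix},\qquad
x=\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix},\qquad
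x'=\begin{pmatrix}\lambda\delta&-\beta/\lambda\\ -\lambda\gamma&\alpha/\lambda\end{pmatrix},
\end{align*}
with $\lambda=e^{\ell/2}$. The traces of $x,x'$ lie in $[2,\lambda+\lambda^{-1}]$. Solving for $\alpha,\delta$ gives $\lambda^{-1}\leq\delta\leq1\leq\alpha\leq\lambda$. Hence $\beta\gamma=\alpha\delta-1=O(\ell^2)$, and $\beta\gamma\neq0$ by irreducibility. The fixed points of $x$ solve $\gamma z^2-(\alpha-\delta)z-\beta=0$. If $\beta\gamma>0$, they have opposite signs. If $\beta\gamma<0$, they have the sign of $\gamma$, and those of $x'$ have the opposite sign. So each side of $d$ contains a fixed point of $x$ or of $x'$.

Let $Z\neq W$ be the block across $d$. By symmetry, assume that $x$ has a fixed point on the side of the base point of $Z$. After a diagonal conjugation this fixed point is $\pm1$. Then $\beta-\gamma=O(\ell)$, so $x,x'$ are $1+O(\ell)$. Consider the ray from $\sqrt{-1}$ to the fixed point. It is perpendicular to the axis of $d$. Along it, the displacement of $x$ stays $O(\ell)$, and $|X|$ grows like $\ell\cosh r$. Let $p$ be its point on the level of the base point of $Z$. Twist along $d$ to bring $p$ within bounded distance of that base point.

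Now $\rho_n$ converges on $Z\cup W$ in the frame of $Z$, and $x\to1$. By Lemma \ref{local}(ii), the limit of $d$ is not trivial. So $Z$ is a non-trivial block with a cusp at $d$. Then $Z\cup W$ is the same block with cusp $x'$ and with an additional removable end $x$. The area has not changed. Repeat until no trivial block is left.
\end{proof}

\subsection{Moving a removable end}

\begin{lemma}\label{side}
Suppose that a minimal configuration has a removable end and no trivial block. Then there is one with these properties in which the two base points of some node $d$ with a removable end lie on the same side of $d$. Moreover, if $\delta_n\to0$ slowly enough, we can arrange that $|X|_o$ is comparable to $\delta_n$ at each removable end of $d$, without changing the translation lengths of the nodes.
\end{lemma}
\begin{proof}
Among the nodes with a removable end, let $d=e^X$ have the greatest translation length. Cut along $d$ and regard a removable end as a small hole that can be dragged through the surface. This changes the marking but not the element $d$. Fix generators for the group of each block with the hole filled in.

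A \emph{position} is a marking obtained by dragging the hole and twisting along nodes, together with a frame for each block. Its \emph{error} is the greatest distance between a generator, read in its frame, and the value of that generator in the limit block. Its \emph{size} is $|X|_o$, where $o$ is the base point of the block $Z$ containing the hole. A sequence of positions with error and size tending to zero is again a minimal configuration.

Let $\Lambda$ be the image of $Z$, and take a loop in $Z$ with limit holonomy $\gamma\in\Lambda$. Dragging the hole around it conjugates each generator by that loop, modulo the normal closure of $d$. Multiply the frame by the holonomy of the loop. The error then grows by at most a constant, depending on the loop, times the size. Read in the old frame, the new base point is close to $\gamma(\sqrt{-1})$. We call this the \emph{push} by $\gamma$.

If $d$ is parabolic, the base points are already on the same side. Otherwise let $\HH^+$ be the closed side of $d$ containing the base point of the other end.

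\smallskip
\emph{Claim.} There are $C,\varepsilon_0>0$, independent of $n$, with the following property. From a position with error and size $\varepsilon$ at most $\varepsilon_0$, one can reach a position whose error is larger by at most $C\varepsilon$, and which either has size at most $\varepsilon/2$, or has size at most $C\varepsilon$ and base point in $\HH^+$.
\smallskip

Read in the frame, $X/\varepsilon$ lies in a compact set. So it is enough to treat $X/\varepsilon$ close to a given vector $X_0$. By Lemma \ref{holonomy}, the limit set of $\Lambda$ is the whole circle. If $X_0$ is hyperbolic, a push brings the base point to either side of its axis. If $X_0$ is parabolic with fixed point $\xi$, and $\Lambda(\sqrt{-1})$ meets every horoball at $\xi$, a push halves the size.

Otherwise $\Lambda$ is a lattice and $\xi$ is a parabolic point. After one push, which changes $\varepsilon$ by a bounded factor, $\xi$ is the fixed point of a cusp loop $a$. Let $a'=ad=e^Y$ be the curve enclosing this cusp and the hole. Note that $|Y|_o$ is comparable to $1$.

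We define a path from $o$. Its first leg is the perpendicular to the axis of $d$. Its second leg is a ray into $\HH^+$ along which $|Y|$ grows at least like a constant times $e^s$, relative to its initial value. Such a ray exists by \eqref{level}, because a closed half-circle of directions contains one with $|h_Y+h_Y'|\geq|Y|/2$. On the first leg $|X|\leq2\varepsilon e^{-s}$. Since $\log|X|$ and $\log|Y|$ are $1$-Lipschitz,
\begin{align}\label{ratio}
|X|\leq C\varepsilon|Y|\qquad\text{along the whole path.}
\end{align}
Let $q$ be the first point of the path after $o$ with $|Y|_q=|Y|_o$. The path starts out almost towards $\xi$. So $q$ comes after any prescribed length $R$ of the first leg, provided that $X/\varepsilon$ is close enough to $X_0$ and the error is small enough. We now bring the base point of the block containing the hole within a distance $K$ of $q$, where $K$ does not depend on $R$.

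If $h_Y(q)=h_Y(o)$, we twist along $a'$. This moves the rest of $Z$ rigidly along the level of $o$.

If $h_Y(q)=-h_Y(o)$, then by \eqref{ratio} the element $a=a'd^{-1}$ is hyperbolic, and its axis separates $o$ from $q$. Where the path crosses this axis we have $|Y|\leq C(\ell(a)+|X|)$. So \eqref{ratio} gives $\ell(d)\leq C\varepsilon\ell(a)<\ell(a)$. By the choice of $d$, the other end of $a$ is a cusp. By Lemma \ref{cusps}, its base point lies on the same side of $a$ as $q$. Twist along $a$, using (T), to bring that base point near $q$. Then take $a'$ as node in place of $a$, which puts the hole in the neighboring block.

In both cases the error grows by $O(\varepsilon)$, since $d$ is $1+O(\varepsilon)$ in the old and the new frame. If $q$ is on the first leg, the new size is at most $2\varepsilon e^{K-R}$, which is as small a multiple of $\varepsilon$ as we need when $R$ is large. If $q$ is on the second leg, the new base point is in $\HH^+$ or within $K$ of the axis of $d$. In the latter case the normalized vector $X$ lies in a compact set of hyperbolic vectors, and one more push suffices. This proves the claim.

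\smallskip
Apply the claim repeatedly, for fixed large $n$. The size cannot drop below $\ell(d)>0$, so the base point reaches $\HH^+$ after finitely many steps. The sizes are bounded by a geometric sequence, so the errors and sizes of all intermediate positions tend to zero with $n$. By Corollary \ref{self}, the hole never enters the block at the other end of $d$. That end therefore stays in $\HH^+$.

For the last assertion, compactness gives finitely many pushes, one of which at least doubles the size and keeps the base point on its side. Repeat until the size first exceeds $\delta_n$. The total error added is $O(\delta_n)$, and pushes do not change the conjugacy classes of the nodes.
\end{proof}

\subsection{Structure of minimal configurations}

\begin{prop}\label{structure}
A minimal configuration has no trivial block and no removable end.
\end{prop}
\begin{proof}
Otherwise, by Lemmas \ref{absorb} and \ref{side}, there is a minimal configuration with non-trivial blocks $Z\neq Z'$ joined by a node $d=e^X$, where the end of $Z$ is removable and the base points are on the same side. We choose $\delta_n$ much larger than the translation lengths of all nodes. Then, in the frame of $Z$, $X/\delta_n$ tends to a parabolic vector $X_0$. A push by a fixed element of the image $\Lambda$ of $Z$ replaces $X_0$ by its conjugate, and we may use any such push. In each of three cases we produce an elliptic curve in a limit.

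\smallskip
\emph{Case 1: the end of $Z'$ is also removable.} By (T), after twisting along $d$, the sequence converges on $Z\cup Z'$. Let $\infty$ be the fixed point of $X_0$. Both blocks are non-elementary, so there are loops $x$ in $Z$ and $y$ in $Z'$ at $d$ whose limits do not fix $\infty$. Powers of $d$ converge to any given translation $z\mapsto z+t$. Since $d\to1$, both $xy_t$ and $x^{-1}y_t$ are limits of curves, where $y_t$ is the translate of $y$. By \eqref{product} their traces are $\frac12\tr x\tr y\pm P(t)$, where $P$ is a quadratic polynomial with a real zero. So one of them vanishes for some $t$.

\smallskip
\emph{Case 2: the end of $Z'$ is a cusp, and $Z$ has a cusp $a$.} After a push, $X_0$ does not commute with the limit of $a$. Let $a'=ad=e^Y$ enclose both ends, and let $Z_0\subset Z$ be the part outside $a'$. Orient $a$ and $d$ as boundaries of $Z$. Then
\begin{align*}
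\tr a'=2+\delta_n\tr(Y_0X_0)+o(\delta_n),
\end{align*}
where $Y_0$ is the limit of $Y$. If $h_{X_0}$ and $h_{Y_0}$ have the same sign, then $\tr(Y_0X_0)<0$ and $a'$ is elliptic. So they have opposite signs.

Put $F(t)=\pm h_X(e^{tY}o)$, with the sign chosen so that $F(0)>0$. The functions $F/\delta_n$ converge to a positive quadratic polynomial. Also $F$ satisfies \eqref{slow} with $\ell=\ell(a')$, where $k>0$ and $k,k'\to0$. So in one direction $F$ increases to infinity, and $F',F''\to0$ wherever $F$ is bounded. Hence, for any $s>0$, there are integers $j_n$ with $F(j_n)\to s$ and $F'(j_n),F''(j_n)\to0$.

Twist $j_n$ times along $a'$. In the frame of $Z_0$, the element $d$ now converges to a parabolic element commuting with the limit of $a'$. Write the limits as $a'(z)=z+\tau$ and $d(z)=z+\tau'$. Then $\tau\tau'<0$, and we choose $s$ so that $\tau'/\tau$ is irrational. The base point is still on the same side of $d$. So by (T), after twisting along $d$, the sequence also converges on $Z'$.

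Choose loops $x$ at $a'$ in $Z_0$ and $y$ at $d$ in $Z'$ whose limits do not fix $\infty$. Put $x'=x^{-1}a'$ and $y'=y^{-1}d^{-1}$, and lift all four limits to matrices with positive lower left entry. If $c,c'$ are these entries for $x,y$, then
\begin{align*}
\tr x+\tr x'=c\tau,\qquad \tr y+\tr y'=-c'\tau'.
\end{align*}
The right-hand sides have the same sign. Exchanging $x$ with $x'$ or $y$ with $y'$ if necessary, we get $\tr x\tr y>0$. By \eqref{product}, $\tr(xy_t)$ vanishes for some $t\in\R$. Twisting along $a'$ and $d$ realizes $xy_t$ as a limit of curves for all $t$ in a coset of the dense group $\Z\tau+\Z\tau'$. So some of these limits are elliptic.

\smallskip
\emph{Case 3: the end of $Z'$ is a cusp, and $Z$ has no cusp.} By Lemma \ref{holonomy}, $\Lambda$ is dense or is a cocompact lattice. By Hedlund's theorem \cite{Hed}, its orbits in $\R^2\setminus\{0\}$ are dense. Thus the $\Lambda$-conjugates of $X_0$ are dense in the half-cone of parabolic vectors containing it.

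Fill in the ends of $Z$. The group of the resulting closed surface has simple generators that pairwise cross once. So some handle has generators $v,w$ whose limits do not commute. If $v,w,vw^{\pm1}$ all had limit trace $\pm2$, then $v$ and $w$ would commute. We may therefore assume that $v$ is hyperbolic. As $w$ is not elliptic, it does not preserve the axis of $v$. So $x=wvw^{-1}$ has a fixed point that is not fixed by $v$. Choose the frame so that this point is $1$ and $v(z)=z/\lambda_n$, with $\lambda_n\to\lambda>1$.

Place the hole in an annulus parallel to $v$. Then $x$ is represented by a loop at $d$ that first crosses the curve $v$, then follows $w$, and goes around the other boundary of the annulus. Twisting along $v$ shows that $v^jxv^{-j}$ is a loop at $d$ for every $j$.

Write $X=(X^++X^0z+X^-z^2)\partial_z$. Multiplying the frame by $v^j$ multiplies $X^+$ by $\lambda_n^j$ and $X^-$ by $\lambda_n^{-j}$. Choose $j_n\to\infty$ so that $\lambda_n^{j_n}\delta_n$ has a positive limit. In the new frames, $d$ converges to $z\mapsto z+s$. Pushes make the limit of $X^+/\delta_n$ range over a dense subset of a half-line. By a diagonal argument we can therefore prescribe $s$ in that half-line. By Weyl's theorem \cite{Weyl} we may take $s$ such that $(\lambda^k/s)_{k\geq0}$ is dense modulo $1$.

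In the new frames, the loop $v^{j_n-k}xv^{k-j_n}$ converges to $x_k=v^{-k}xv^k$. This element has the same multiplier as $x$ and fixes $\lambda^k$. Its other fixed point is $\lambda^k\zeta$, for a fixed $\zeta\in(\R\cup\{\infty\})\setminus\{1\}$. So for every $t\in\R$, the conjugates of the $x_k$ by powers of $d$ accumulate on the dilation $x_{(t)}$ with center $t$ and a fixed ratio $\lambda^{\pm1}$.

The new base points lie on the same side of $d$ as before. By (T), after twisting along $d$, the sequence converges on $Z'$ in the new frames. Choose a loop $y$ at $d$ in $Z'$ whose limit does not fix $\infty$, oriented so that $xy$ is simple. Then $x_{(t)}y$ is a limit of curves, and its trace is a non-constant affine function of $t$. It vanishes for some $t$.

\smallskip
Each case contradicts $(*)$.
\end{proof}

\begin{cor}\label{exists}
Under $(*)$ there is $z\in\T$ such that $u(z)$ is holomorphic or anti-holomorphic. In particular $e\neq0$.
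\end{cor}
\begin{proof}
Take a minimal configuration. By Proposition \ref{structure} and Lemma \ref{cusps}, all blocks have the same sign, and at each node the base points are on opposite sides of the axis. Truncate the cusps along horocycles. For large $n$, deform each truncated block to a branched structure with holonomy $\rho_n$. The levels of the nodes converge smoothly to horocycles, so we can arrange that each boundary curve develops onto a level. Near that boundary the block lies on the side of the level away from the axis. For each node $d$, glue in the strip between the two levels, taken modulo $d$. The result is a branched hyperbolic structure on $\Sigma$ with holonomy $\rho_n$.
\end{proof}

\section{The minimum locus}\label{sec4}

For $e>0$, let $\mathcal M_\rho\subset\T$ be the set where $u(z)$ is holomorphic. When it is not empty, it is the minimum locus of $E_\rho$. Let $\ell_z$ denote geodesic length in the smooth hyperbolic metric of $z$. For $z\in\mathcal M_\rho$ the map $u(z)$ is $1$-Lipschitz by the Schwarz-Pick lemma.

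\begin{prop}\label{bounded}
If $\rho$ satisfies $(*)$, every connected component $\mathcal L$ of $\mathcal M_\rho$ has relatively compact image in moduli space.
\end{prop}
\begin{proof}
We first show that there are $\varepsilon,C>0$ such that, for $z\in\mathcal M_\rho$ and every curve $d$,
\begin{align}\label{compare}
\ell_z(d)\leq\varepsilon\quad\Longrightarrow\quad\ell_z(d)\leq C\ell(\rho(d)).
\end{align}
Lemma \ref{limit} applies to any sequence $z_n$ in $\mathcal M_\rho$. Let $d$ be one of its nodes. By Proposition \ref{structure} and Lemma \ref{cusps}, the two base points lie on opposite sides of the axis, each at distance $\log(1/\ell(d))+O(1)$ from it. They are the images of two points joined across the collar by a path of length $2\log(1/\ell_{z_n}(d))+O(1)$. Since $u(z_n)$ is $1$-Lipschitz, $\ell_{z_n}(d)=O(\ell(d))$. This proves \eqref{compare}, by contradiction.

Fix $z_0\in\mathcal L$, and take $\varepsilon$ smaller than its systole and $C\geq1$. Suppose $\ell_z(d)<\varepsilon/C$ for some $z\in\mathcal L$. Then $C\ell(\rho(d))<\varepsilon$. By \eqref{compare}, the continuous function $\ell_\bullet(d)$ on $\mathcal L$ omits the value $\varepsilon$. It is below $\varepsilon$ at $z$ and above $\varepsilon$ at $z_0$, which is impossible. So the systole is bounded below on $\mathcal L$.
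\end{proof}

The next proposition needs no assumption on curves or on the kernel.

\begin{prop}\label{unbounded}
If $0<e<2g-2$, no connected component $\mathcal L$ of $\mathcal M_\rho$ has relatively compact image in moduli space.
\end{prop}
\begin{proof}
Suppose the contrary. Let $\mathcal K$ be the closure of $\Mod\cdot(\mathcal L\times\{\rho\})$ in $\T\times\Rep_e$. The developing maps are $1$-Lipschitz, so $\mathcal K/\Mod$ is compact. Every point of $\mathcal K$ is a branched hyperbolic structure, and it has a branch point because $e<2g-2$.

Let $U$ be a small closed disc around a branch point, on which the developing map is $w\mapsto w^m$ with $m\geq2$. A \emph{move} replaces it on $U$ by another branched covering of the same round disc, with the same boundary values; compare \cite{CDF}. The holonomy does not change. Such coverings are parametrized by Blaschke products of degree $m$ with a marked boundary preimage, so they form a connected family. Hence this operation, applied to any disc that properly covers a round disc, preserves $\mathcal L$. If structures converge, the disc $U$ is a limit of such discs. So $\mathcal K$ is invariant under moves.

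For $\eta\in H^1(\Sigma,\Z)$, let $\|\eta\|$ be the $L^2$ norm of its harmonic representative. On $U$ write this representative as $d\re F$, with $F$ holomorphic and $F(0)=0$. We show:
\begin{itemize}
\item[(a)] if $F$ is a function of $w^m$, then every move in $U$ preserves $\|\eta\|$;
\item[(b)] otherwise some move in $U$ strictly decreases $\|\eta\|$.
\end{itemize}
In case (a), $\re F$ is the pull-back of a harmonic function on the round disc. Pulling that function back by the new covering gives a harmonic form in the class $\eta$ with the same norm.

In case (b), put $\zeta=e^{2\pi\sqrt{-1}/m}$. The harmonic function $\re(F(w)-F(\zeta w))$ vanishes at $0$ and is not identically zero. So it vanishes along a short analytic arc $\gamma$ starting at $0$. Cut along $\gamma$ and $\zeta\gamma$. Using the rotation by $\zeta$, glue the left bank of each arc to the right bank of the other. The result is again a disc, and $w^m$ is a branched covering on it. So this is a move. The function $\re F$ stays continuous and keeps its Dirichlet integral. If it were harmonic on the new surface, it would continue across $\gamma$ as $\re F(\zeta w)$, and the two functions would agree identically. So the new harmonic representative has strictly smaller norm.

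Now consider points of $\mathcal K$ together with linearly independent classes $\eta_1,\dots,\eta_{2g}\in H^1(\Sigma,\Z)$. Minimize $\|\eta_1\|$ over all such data. Among the minimizers minimize $\|\eta_2\|$, and so on. Each minimum is attained, because $\mathcal K/\Mod$ is compact and, over a compact subset of $\T$, only finitely many integral classes have norm below a given bound. Suppose that the set of data over which $\|\eta_j\|$ is minimized is invariant under moves. At a minimizer, (b) cannot occur for $\eta_j$. By (a), the set of minimizers is again invariant under moves.

By induction we obtain a structure for which every $\eta_j$ is in case (a) at a branch point. The $\eta_j$ span $H^1(\Sigma,\R)$, so every holomorphic $1$-form vanishes at that point. This is impossible, since the canonical system of a Riemann surface of positive genus has no base point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
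By Corollary \ref{exists}, after conjugating by a reflection if necessary, $e>0$ and $\mathcal M_\rho$ is not empty. Propositions \ref{bounded} and \ref{unbounded} force $e=2g-2$. Thus there is no branch point, and $\rho$ is Fuchsian.
\end{proof}

\section{Dense orbits and minima of the energy}\label{sec5}

We use two published results. March\'e and Wolff \cite[Theorem 1.6]{MW} proved that, under \eqref{range}, $\Mod$ acts ergodically on the set $\mathcal N\subset\Rep_e$ of characters that send some curve to a non-hyperbolic element. DeBlois and Kent \cite{DK} proved that faithful representations are dense in $\operatorname{Hom}(\pi_1(\Sigma),G)$. Each non-trivial relation therefore defines a nowhere dense analytic subset, and faithful characters have full measure.

A faithful representation is irreducible on every pair of pants, since the stabilizer of a point of $\partial\HH$ is solvable. By Theorem \ref{E}, every faithful $\rho\in\Rep_e$ has an elliptic curve, and this curve has infinite order. So the set
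\begin{align*}
\mathcal D=\bigcup_cU_c^\infty\subset\mathcal N
\end{align*}
contains all faithful characters. It has full measure, and $\Mod$ acts ergodically on $\Rep_e$.

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Let $\rho\in\mathcal D$. By Proposition \ref{interior} its orbit closure has positive measure. Being invariant, it has full measure, and being closed, it is all of $\Rep_e$. This applies in particular to faithful $\rho$.

Conversely, suppose that the orbit of $\rho$ is dense. By \eqref{dual}, some curve has non-constant elliptic trace on an open subset of $\Rep_e$. So the elliptic curves of $\rho$ have infinitely many traces. By Selberg's lemma, the elements of finite order in the image of $\rho$ have bounded order, hence finitely many traces. Thus $\rho\in\mathcal D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Theorem \ref{B}, the set of points with dense orbit is $\mathcal D$. By Proposition \ref{ac}, $\nu|_{\mathcal D}$ has a density with respect to $\mu$. This density is invariant, so it is constant.
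\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
Take any $z\in\T$ and distinct points $p_1,\dots,p_r$ on it. Since $\sum m_i<2g-2$, there is a conformal hyperbolic metric with cone angle $2\pi(m_i+1)$ at $p_i$ \cite{Tro}. Its holonomy $\sigma$ lies in $\Rep_e$. By Theorem \ref{A}, there are $\varphi_n\in\Mod$ with $\rho\circ\varphi_n\to\sigma$. The Ehresmann-Thurston principle gives branched hyperbolic structures with holonomy $\rho\circ\varphi_n$, with the same branch orders, and with complex structures $z_n\to z$. After changing the marking by $\varphi_n$, each $z_n$ is a point of $\mathcal M_\rho$ with the required branch orders. At such a point $E_\rho$ takes its minimum value $2\pi e$.
\end{proof}

\end{document}
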